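\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{quest}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\length}{length}

\title[Anticanonical Calabi--Yau varieties]{Anticanonical Calabi--Yau varieties: bounding hypersurfaces and generalized complete intersections}
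\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Calabi--Yau varieties obtained by adjunction, with no positivity assumption on the ambient space or on the equations.

We prove that irreducible anticanonical divisors that form plt pairs with rationally connected varieties are birationally bounded in every dimension. This answers a question of Sano, who settled the case of surfaces in threefolds.

For Calabi--Yau manifolds of odd dimension, we prove the same when the ambient space is any projective local complete intersection. As a consequence, the generalized complete intersection Calabi--Yau threefolds (gCICY) of Anderson, Apruzzi, Gao, Gray and Lee are finite in number up to deformations and flops, over all codimensions and all degrees, positive or negative.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

All varieties and schemes are over $\C$. A singular variety is called rationally connected if its smooth projective models are.

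\section{Introduction}

The usual way to produce a Calabi--Yau manifold is to impose equations on a smooth projective variety $P$, choosing their degrees so that they add up to $-K_P$. One would like to know whether this can give infinitely many families in a given dimension. Finiteness is known when the data are positive:

\smallskip
-- complete intersections in products of projective spaces form a finite list \cite{GH,CDLS};

-- complete intersections of base point free divisors in Fano varieties, including the Batyrev--Borisov manifolds, are birationally bounded independently of the codimension, by Borisov and Li \cite{BL}.
\smallskip

Without positivity, the closest result is due to Sano \cite{Sa}: irreducible anticanonical surfaces that form plt pairs with threefolds are birationally bounded. He asked for the analogue in rationally connected varieties of higher dimension \cite[Section 4]{Sa}.

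In this text we answer his question, and then treat the possibly singular and reducible ambient spaces that appear when the equations are imposed one at a time.

\subsection{Some motivating examples: negative degrees and cones}

\begin{exa}[\cite{AAGGL}]\label{exneg}
Let $Y\subset\PP^1\times\PP^4$ be a general hypersurface of bidegree $(3,2)$. The bundle $\OO(-1,3)$ has no sections on $\PP^1\times\PP^4$, but it has sections on $Y$, where it is anticanonical. A general one defines a Calabi--Yau threefold $X$ with Hodge numbers $(2,46)$.

Once negative degrees are admitted, fixing the sum of the degrees no longer bounds them. What we shall use instead is a fibration. Here $Y\to\PP^1$ is a family of quadrics, and $-K_Y$ polarizes the K3 fibres of $X\to\PP^1$. The volume of this polarization is $54$, the anticanonical degree of a quadric threefold.
\end{exa}

\begin{exa}\label{excone}
1. The ambient spaces themselves are unbounded. A quintic threefold $X\subset\PP^4$ remains anticanonical after we blow up $\PP^4$ along any smooth surface in $X$.

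2. Every Calabi--Yau manifold is an anticanonical Cartier divisor in the normal projective cone over it, and this cone is Gorenstein. It is also one of the two components of an anticanonical divisor in its product with $\PP^1$. So we have to restrict the singularities and require the divisor to be connected: otherwise we would be asking about all Calabi--Yau manifolds.

3. Let a Calabi--Yau manifold $X$ of even dimension have a free involution $\iota$. Then $X$ is a connected anticanonical divisor in the smooth quotient of $X\times\PP^1$ by $(x,t)\mapsto(\iota x,1/t)$.
\end{exa}

\subsection{Generalized complete intersections}

\begin{defin}\label{defmain}
1. A \emph{Calabi--Yau $n$-fold}, $n\geqslant3$, is a smooth connected projective variety with a Ricci-flat K\"ahler metric of holonomy $SU(n)$. Every simply connected projective $n$-fold with trivial canonical bundle and no holomorphic $p$-forms for $0<p<n$ is of this kind.

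2. A Calabi--Yau $n$-fold $X$ is a \emph{generalized complete intersection} in a smooth projective variety $P$, if there is a chain of subschemes
$$P=Y_0\supset Y_1\supset\cdots\supset Y_k=X$$
and line bundles $L_1,\ldots,L_k$ on $P$ with $L_1\otimes\cdots\otimes L_k\simeq\omega_P^{-1}$, such that $Y_i$ is an effective Cartier divisor in $Y_{i-1}$, given by a section of $L_i|_{Y_{i-1}}$.

3. A set of varieties is \emph{birationally bounded}, if there is one projective morphism of schemes of finite type such that each of these varieties is birational to a fibre.
\end{defin}

For a product of projective spaces $P$, part 2 defines the gCICYs of \cite{AAGGL}. The intermediate schemes $Y_i$ are local complete intersections (lci). They need not be smooth, normal or irreducible, since the linear systems involved may have base loci.

\begin{problem}
1. (\cite{Sa}) Are irreducible plt anticanonical divisors of rationally connected varieties birationally bounded in each dimension?

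2. Can the classification of gCICY threefolds, proposed and begun in \cite{AAGGL}, result in a finite list?
\end{problem}

The terminology for pairs is recalled in Section \ref{seccrit}.

\begin{theorem}\label{thrc}
Fix $n\geqslant1$. Consider projective plt pairs $(V,S)$ such that $V$ is rationally connected of dimension $n+1$, the divisor $S$ is prime, and $K_V+S\equiv0$. Then the varieties $S$ are birationally bounded.
\end{theorem}

\begin{theorem}\label{thlci}
For every $n\geqslant 3$, there is a birationally bounded set $\mathcal B_n$ with the following property. Let a Calabi--Yau $n$-fold $X$ be a Cartier divisor in a connected projective lci scheme $Y$, with $\omega_Y(X)\simeq\OO_Y$. Then at least one of the following holds:

1) $X\in\mathcal B_n$;

2) $n$ is even, $Y$ has a connected \'etale double cover, and $X$ is birational to an \'etale double cover of a smooth projective variety.
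\end{theorem}

\begin{cor}\label{corg}
1. For odd $n$, the Calabi--Yau $n$-folds that are generalized complete intersections are birationally bounded. The bound is independent of $P$, $k$ and the bundles $L_i$.

2. There are finitely many smooth projective families of threefolds, such that every generalized complete intersection Calabi--Yau threefold is connected by flops to one of their members. In particular, this holds for all gCICY threefolds.
\end{cor}

\begin{rem}
1. The word ``birationally'' cannot be omitted from Theorem \ref{thrc}, already for $n=2$: see Oguiso's example in \cite{Sa}. The second alternative of Theorem \ref{thlci} describes Example \ref{excone}.3.

2. We do not remove the flops from Corollary \ref{corg}, so we do not claim that there are finitely many diffeomorphism types. Our bounds are not effective.

3. Boundedness of arbitrary Calabi--Yau manifolds is under active study; see the recent preprints \cite{Xu} on Picard ranks and Hodge numbers, and \cite{Li} on threefolds and their cup forms. We do not use these works.
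\end{rem}

Theorem \ref{thrc} has a short proof (Section \ref{secrc}). Following Sano, we pass to a Mori fibre space, and then apply recent boundedness theorems of Birkar and of Jiang, Jiao and Zhu, recalled in Section \ref{seccrit}. Most of the work goes into Theorem \ref{thlci}, for which we:

\smallskip
-- show that $Y$ is a chain of components, which can end in three ways (Section \ref{secchain});

-- bound $X$ when the chain ends like a cone, by bounding the multiplicity of the vertex (Section \ref{secvertex});

-- deal with the other two endings by Grothendieck's purity theorem (Section \ref{secpur}).

\section{Criteria of boundedness}\label{seccrit}

\subsection{Calabi--Yau pairs}
A \emph{pair} $(V,\Delta)$ is a normal variety with an effective $\Q$-divisor such that $K_V+\Delta$ is $\Q$-Cartier. The log discrepancy of a prime divisor $E$ over $V$ is denoted by $a(E,V,\Delta)$. The pair is \emph{lc}, \emph{klt} or \emph{$\varepsilon$-lc}, if all log discrepancies are $\geqslant0$, $>0$ or $\geqslant\varepsilon$ respectively. It is \emph{plt}, if it is lc and all exceptional divisors have positive log discrepancy. An \emph{lc place} of an lc pair is a divisor of log discrepancy $0$.

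A \emph{Calabi--Yau pair} is a projective pair with $K_V+\Delta\sim_\Q0$. For lc pairs, this is equivalent to $K_V+\Delta\equiv0$ by \cite{Go}. If $V\dashrightarrow V'$ is a birational map of normal projective varieties whose inverse contracts no divisor, then the image of a Calabi--Yau pair is a Calabi--Yau pair with the same log discrepancies.

We rely on the following results.

\begin{theorem}\label{thknown}
Fix $d$ and positive numbers $\varepsilon$ and $v$.

1. (\cite{B21}) The degrees $(-K_F)^d$ of $\varepsilon$-lc Fano varieties $F$ of dimension $d$ are bounded.

2. (\cite{B23b}) If $(Z,B)$ is an $\varepsilon$-lc Calabi--Yau pair of dimension $d$ and $Z$ is rationally connected, then $Z$ is isomorphic in codimension one to a member of a bounded family of normal projective varieties.

3. (\cite[Corollary 1.9]{JJZ}, extending \cite{J}) Consider $\varepsilon$-lc Calabi--Yau pairs $(S,B)$ of dimension $d$ that have

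-- a surjective morphism with connected fibres onto a normal rationally connected projective variety $Z$, and

-- a $\Q$-Cartier integral Weil divisor, ample over $Z$, whose volume on a general fibre is at most $v$.

\noindent Then the varieties $S$ are birationally bounded. (If $Z$ is a point, this is due to \cite{B23a}.)
\end{theorem}

\begin{theorem}[{\cite{HMX}, \cite[Lemma 2.48]{B19}}]\label{thgap}
For every $d$ there is $\varepsilon\in(0,1]$ such that, for every $\Q$-factorial plt Calabi--Yau pair $(V,S)$ of dimension $d$ with $S$ reduced, all non-zero log discrepancies are at least $\varepsilon$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{FS}, \cite{B24}}]\label{thconn}
Let $(V,\Delta)$ be a Calabi--Yau pair with arbitrary singularities, whose non-klt locus is disconnected. Then the pair is lc and has exactly two lc places. They have disjoint centres, are birational to each other, and appear on every dlt model.
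\end{theorem}

\begin{rem}\label{remadj}
We also use divisorial adjunction \cite[Section 4.1]{K13}. Let $(V,\Delta)$ be plt with $\Delta$ reduced, and let $S$ be a component of $\Delta$. Then $S$ is normal, and $(K_V+\Delta)|_S=K_S+B$, where $B$ is the different.

1. Transversally to a prime divisor of $S$, the variety $V$ has a cyclic quotient singularity of some order $r$, and the corresponding coefficient of $B$ is $1-1/r$. If $K_V+\Delta$ is Cartier, then $B$ is integral. In this case $B=0$, and $V$ is smooth at the generic point of every divisor of $S$.

2. If all non-zero log discrepancies of $(V,\Delta)$ are at least $\varepsilon$, then $(S,B)$ is $\varepsilon$-lc.
\end{rem}

\subsection{Quotients}
The criterion of Theorem \ref{thknown}.3 has a version for double covers.

\begin{lemma}\label{lemdouble}
Fix $d$ and $\varepsilon$. Consider $\varepsilon$-lc Calabi--Yau pairs $(S,B)$ of dimension $d$ with a generically finite morphism of degree $2$ onto a normal rationally connected projective variety $Z$. Then the varieties $S$ are birationally bounded.
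\end{lemma}

\begin{proof}
Passing to the Stein factorization, assume that $q:S\to Z$ is finite, with the Galois involution $\iota$. Replace $B$ by $(B+\iota^*B)/2$: the pair remains $\varepsilon$-lc and Calabi--Yau. Now $K_S+B=q^*(K_Z+B_Z)$ for an effective $B_Z$, and $(Z,B_Z)$ is an $\varepsilon/2$-lc Calabi--Yau pair \cite[Proposition 5.20]{KM98}.

By Theorem \ref{thknown}.2, $Z$ is isomorphic in codimension one to a variety $Z_1$ with a very ample divisor $H$ of bounded degree. The normalization $S_1$ of $Z_1$ in $\C(S)$ is isomorphic to $S$ in codimension one, so it carries an $\varepsilon$-lc Calabi--Yau pair. The pullback of $H$ to $S_1$ is ample, of bounded volume $2H^d$. Apply Theorem \ref{thknown}.3 over a point.
\end{proof}

The next lemma provides rationally connected bases. Its first part is well known, cf.\ \cite{KL}.

\begin{lemma}\label{lemimage}
Let $X$ be a Calabi--Yau $n$-fold with a holomorphic volume form $\omega$, and let $X\dashrightarrow Z$ be a dominant map. Then $Z$ is rationally connected in each of the following cases:

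1) $\dim Z<n$;

2) $\dim Z=n$, and $\C(X)\supset\C(Z)$ is ramified at a divisor $Q$ over $X$ with $\ord_Q\omega=0$.
\end{lemma}

\begin{proof}
Take $Z$ smooth and projective. Let $T$ be a smooth projective model of the base of its maximal rationally connected fibration, and set $p=\dim T$. Suppose that $p>0$. Then $K_T$ is pseudo-effective by \cite{GHS} and \cite{BDPP}. Resolve the map to $T$ by $\mu:X'\to X$ and $g:X'\to T$. The divisor $D=\mu_*g^*K_T$ is pseudo-effective, and pulling back $p$-forms gives a non-zero map $\OO_X(D)\to\Omega^p_X$.

If $p<n$, then $\Lambda^p\C^n$ is an irreducible representation of $SU(n)$ of dimension greater than $1$. So $\Omega_X^p$ is stable of degree $0$ for the K\"ahler class of the metric. Thus $D$ has negative degree, a contradiction.

If $p=n$, we are in case 2, and $\C(T)=\C(Z)$. The form $\omega$ vanishes along all exceptional divisors over $X$, so $Q$ is a divisor on $X$ itself. Its strict transform is a component of the effective ramification divisor $G=K_{X'}-g^*K_T$. Hence $D\sim-\mu_*G$ has negative degree again.
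\end{proof}

\section{Rationally connected ambient varieties}\label{secrc}

\begin{prop}\label{propmfs}
Let $(V,S)$ be a plt Calabi--Yau pair of dimension $n+1$ with $S$ prime. It is birational to a plt Calabi--Yau pair $(V',S')$ with the same log discrepancies, such that $S'$ is birational to $S$, and $V'$ has a Mori fibration $V'\to Z$ with $S'$ ample over $Z$.

The varieties $S$ for which $Z$ is rationally connected form a birationally bounded set, depending only on $n$.
\end{prop}

\begin{proof}
After a small modification, $V$ is $\Q$-factorial and klt. Since $K_V\equiv-S$ is not pseudo-effective, a $K_V$-MMP ends with a Mori fibration $V'\to Z$ by \cite{BCHM}. The pushforward $S'\equiv-K_{V'}$ of $S$ is ample over $Z$, so $S$ has not been contracted. The log discrepancies of the pair are unchanged, so $S'$ is its only lc place, and $(V',S')$ is plt.

Take $\varepsilon$ from Theorem \ref{thgap} for $d=n+1$. Then $V'$ is $\varepsilon$-lc. So is the Calabi--Yau pair $(S',B)$ given by adjunction, by Remark \ref{remadj}.2. A general fibre $F$ of $V'\to Z$ is an $\varepsilon$-lc Fano variety; denote its dimension by $f$. Assume now that $Z$ is rationally connected.

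If $f=1$, then $S'\cdot F=2$, and Lemma \ref{lemdouble} applies to $S'\to Z$.

If $f\geqslant2$, then $S'\cap F$ is ample on $F$, hence connected. As $Z$ is normal, $S'\to Z$ has connected fibres. The orders $r$ in Remark \ref{remadj}.1 are at most $1/\varepsilon$. So, for $N=\lfloor1/\varepsilon\rfloor!$, the class $-NK_{V'}|_{S'}$ is represented by a $\Q$-Cartier integral Weil divisor. It is ample over $Z$, and its volume on $S'\cap F$ equals
$$N^{f-1}(-K_F)^{f-1}\cdot S'|_F=N^{f-1}(-K_F)^f.$$
This is bounded by Theorem \ref{thknown}.1, so Theorem \ref{thknown}.3 applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrc}]
The base $Z$ in Proposition \ref{propmfs} is dominated by $V$, so it is rationally connected.
\end{proof}

\section{The ambient scheme is a chain}\label{secchain}

In Sections \ref{secchain}--\ref{secpur}, we fix $X\subset Y$ as in Theorem \ref{thlci}, and denote the volume form of $X$ by $\omega$. The scheme $Y$ is Cohen--Macaulay of pure dimension $n+1$. It is smooth along $X$, because $X$ is a smooth Cartier divisor.

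\subsection{Conductors}
Let $\nu:V\to Y$ be the normalization of an irreducible component along which $Y$ is generically reduced. Evaluation at $1$ identifies $\mathcal Hom(\nu_*\OO_V,\OO_Y)$ with an ideal of $\OO_Y$. This ideal maps isomorphically onto an ideal $\OO_V(-C)$, where $C$ is an effective integral Weil divisor, the \emph{conductor}. Duality for the finite map $\nu$ gives $\OO_V(K_V+C)\simeq\nu^*\omega_Y$. Therefore
$$K_V+\Delta\sim0\quad\mbox{for}\quad\Delta:=C+\nu^*X.$$

\begin{lemma}\label{lemnode}
Let a prime divisor $D\subset V$ have coefficient $c$ in $C$. If $c=0$, then $Y$ is smooth at the generic point of $\nu(D)$. If $c=1$, then $Y$ has two smooth transversal branches there, i.e.\ a node.
\end{lemma}

\begin{proof}
Let $(R,\mm)$ be the completed strict henselization of $Y$ at this point. It is a one-dimensional complete intersection over an algebraically closed field $\kappa$. Let $R\to\kappa[[t]]$ be the normalization of a branch that corresponds to $D$, and let $\pp$ be its kernel. The ideal $I=\Hom_R(\kappa[[t]],R)\subset R$ maps isomorphically onto $t^c\kappa[[t]]$. For $c=0$ this gives $I=R=\kappa[[t]]$.

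For $c=1$, it shows that $R\to\kappa[[t]]$ is onto, that $\mm=I\oplus\pp$, and that $I$ has one generator $x$. Let $y_1,\ldots,y_e$ be minimal generators of $\pp$; here $e\geqslant1$, since $c\neq0$. Then $x,y_1,\ldots,y_e$ minimally generate $\mm$, so
$$R=\kappa[[x,y_1,\ldots,y_e]]/\mathfrak a,$$
where $\mathfrak a$ is generated by $e$ series of order at least $2$. As $I\pp\subset I\cap\pp=0$, the ideal $\mathfrak a$ contains $xy_1,\ldots,xy_e$. These $e$ quadrics are linearly independent, so they generate $\mathfrak a$. But they generate an ideal of height $1$. Hence $e=1$, and $R=\kappa[[x,y]]/(xy)$.
\end{proof}

\subsection{Three endings}

\begin{prop}\label{propchain}
The scheme $Y$ is reduced. Its normalized components can be ordered as $(V_1,\Delta_1),\ldots,(V_s,\Delta_s)$ so that the following holds. All divisors $S_i$ and $E_i$ below are prime and birational to $X$, and $S_1=X$.

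1. For $i<s$, we have $\Delta_i=S_i+E_i$, the pair is plt, and $E_i$ is glued to $S_{i+1}$.

2. The last pair is of one of three kinds:

-- a \emph{cap}: $\Delta_s=S_s$, and the pair is plt;

-- a \emph{fold}: $\Delta_s=S_s+E_s$, the pair is plt, and $E_s$ is glued to itself by an involution;

-- a \emph{cone}: $\Delta_s=S_s$, and the pair is lc with exactly one more lc place $E_s$, whose centre has codimension at least $2$ and is disjoint from $S_s$.

3. The gluings form a regular involution $\tau$ of the total conductor, and the fibres of $\nu:\bigsqcup V_i\to Y$ are the orbits of $\tau$ and single points outside the conductor. Outside the conductor, $\nu$ is an open embedding.
\end{prop}

\begin{proof}
(i) Let $(V,\Delta)$ be as in the preceding subsection. Suppose that $\Delta$ has a component $S$ of coefficient $1$ which is birational to $X$. We claim that the pair is plt near $S$.

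On the normalization $\bar S$, adjunction gives $K_{\bar S}+B\sim0$ with $B$ effective. The divisor of $\omega$ on $\bar S$ is effective too. So both are zero. Thus $\omega$ generates the canonical sheaf of $\bar S$ and is holomorphic on a resolution, which means that $\bar S$ has canonical singularities. The claim follows by inversion of adjunction \cite[Theorem 4.9]{K13}.

(ii) So $S$ is a connected component of the non-klt locus. If there is no other, we have a cap. Otherwise, by Theorem \ref{thconn}, the pair is lc and has exactly one more lc place $E$, birational to $X$. Since $\Delta$ is integral, each of its components is an lc place. If $E$ is exceptional, we therefore have a cone.

If $E$ is not exceptional, then $\Delta=S+E$, and the pair is plt. We shall always have $\nu^*X=S$ or $\nu^*X=0$, so $E$ has coefficient $1$ in the conductor. By Lemma \ref{lemnode}, $Y$ has a node along $\nu(E)$. If both branches come from $E$, we have a fold. If not, the second branch gives another normalized component, along which $Y$ is generically reduced, or another divisor on $V$. In both cases we get a new conductor divisor of coefficient $1$, birational to $E$.

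(iii) Start with the component containing $X$, and repeat (i) and (ii) for each new divisor. A new divisor cannot lie on a component that has already been met: the other divisors of $\Delta$ on those components are $X$ and the branches of the preceding nodes. So the process stops at a cap, a fold or a cone $V_s$.

By Lemma \ref{lemnode}, no further component of $Y$ meets $\nu(V_1)\cup\cdots\cup\nu(V_s)$ in codimension one. A connected Cohen--Macaulay scheme is connected in codimension one, both globally and locally \cite{Ha}. So there are no further components. Being Cohen--Macaulay and generically reduced, $Y$ is reduced.

(iv) The total conductor is normal by (i), and is finite of degree two over its image. So the exchange of branches is a regular involution $\tau$. The points of $\nu^{-1}(y)$ correspond to the analytic branches of $Y$ at $y$. If the branches at two different points $p$ and $q$ meet in codimension one, then $q=\tau(p)$ by continuity. Local connectedness in codimension one now describes the fibres of $\nu$. Outside the image of the conductor, $Y$ is Cohen--Macaulay and smooth in codimension one, hence normal.
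\end{proof}

\section{Cones and multiplicities}\label{secvertex}

In Example \ref{excone}.2, the multiplicity of the vertex can be arbitrarily large. This does not happen for complete intersections. The proof below follows the method of \cite{HW} and \cite{Sh}, who obtained multiplicity bounds from the Brian\c con--Skoda theorem.

\begin{lemma}\label{lemmult}
Let $(R,\mm)$ be the local ring of a variety at the generic point of a subvariety of codimension $m$. Assume that $R$ is a normal lc complete intersection, klt outside the closed point. Then its multiplicity satisfies $e(R)\leqslant\binom{2m}{m}$.
\end{lemma}

\begin{proof}
Take a log resolution $\mu:U\to\Spec R$ with $\mm\OO_U=\OO_U(-F)$, and let $K$ be the relative canonical divisor. It is integral, its coefficients are at least $-1$, and the negative ones lie over the closed point. So $K\geqslant-F$.

The closed fibre of $\mu$ has dimension less than $m$. So $m$ general elements of $\mm$ generate $\OO_U(-F)$, and the ideal $J\subset R$ that they generate is $\mm$-primary. Their Koszul complex, twisted by $K-mF$, is an exact sequence
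$$0\to\OO_U(K)\to\cdots\to\OO_U(K-(m-1)F)^{\oplus m}\to\OO_U(K-mF)\to0.$$
Its terms have no higher direct images, by the relative Kawamata--Viehweg vanishing. So it remains exact after applying $\mu_*$, and
$$\mm^{m+1}\subset\mu_*\OO_U(K-mF)=J\cdot\mu_*\OO_U(K-(m-1)F)\subset J.$$

The ring $R/J$ is an Artinian complete intersection. Write it as the quotient of a power series ring in $c$ variables, over a field of characteristic zero, by $c$ series of order at least $2$. Their Jacobian determinant generates the socle of $R/J$, and lies in the $c$-th power of the maximal ideal. Hence $c\leqslant m$. Thus $R/J$ is spanned by monomials of degree at most $m$ in at most $m$ variables, and $e(R)\leqslant\length R/J\leqslant\binom{2m}{m}$.
\end{proof}

\begin{prop}\label{propcone}
The manifolds $X$ for which the chain ends with a cone are birationally bounded.
\end{prop}

\begin{proof}
Drop the index $s$. Let $W\subset V$ be the centre of $E$, let $m\geqslant2$ be its codimension, and let $(R,\mm)$ be the local ring of $V$ at its generic point. By Proposition \ref{propchain}.3, $R$ is a local ring of $Y$. So it satisfies the assumptions of Lemma \ref{lemmult}.

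(i) Take a $\Q$-factorial dlt model of $(V,S)$. Its only exceptional divisor is $E$. Let $\pi:V'\to V$ be its canonical model over $V$ for the klt boundary $\frac12(S+E)$, which exists by \cite{BCHM}. If $E$ were contracted on $V'$, then $\pi$ would be small, and $V$ would be klt near $W$. So $E$ survives, and $(V',S+E)$ is plt with $K_{V'}+S+E\sim0$. The divisor
$$K_{V'}+\tfrac12(S+E)\sim_\Q-\tfrac12(S+E)$$
is $\pi$-ample. As $S$ and $E$ are disjoint, $-E$ is $\Q$-Cartier and $\pi$-ample over a neighbourhood of $W$.

By Remark \ref{remadj}, the variety $E$ has canonical singularities and $K_E\sim0$, and the class $A:=-E|_E$ is represented by an integral Weil divisor. Let $E\to Z\to W$ be the Stein factorization. Then $A$ is ample over $Z$. Since $\dim Z=n+1-m<n$, the base $Z$ is rationally connected by Lemma \ref{lemimage}.1.

(ii) The volume of $A$ on a general fibre of $E\to Z$ is at most the degree $A^{m-1}$ on the generic fibre of $E\to W$, taken over $\C(W)$. Consider the ideals
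$$\mathfrak a_j=\{h\in R\mid\ord_Eh\geqslant j\}=\bigl(\pi_*\OO_{V'}(-jE)\bigr)_W.$$
Choose $r$ such that $rE$ is Cartier. For large $j$, Serre vanishing identifies $\mathfrak a_{jr}/\mathfrak a_{(j+1)r}$ with $H^0(\OO_{rE}(-jrE))$, computed over $\Spec R$. Its length is asymptotic to $r(jr)^{m-1}A^{m-1}/(m-1)!$. Summing over $j$, and using $\mm^{jr}\subset\mathfrak a_{jr}$, we get
$$A^{m-1}=\lim_{j\to\infty}\frac{m!\,\length R/\mathfrak a_{jr}}{(jr)^m}\leqslant e(R)\leqslant\binom{2m}{m}.$$
As $m\leqslant n+1$, Theorem \ref{thknown}.3 applies to $E\to Z$.
\end{proof}

\section{Caps, folds and purity}\label{secpur}

We attach a \emph{base} $Z$ to each of the two remaining endings. For a fold, it is $E_s/\tau$. For a cap, it is the base of the Mori fibration in Proposition \ref{propmfs}. If $Z$ is rationally connected, then $X$ lies in a birationally bounded set. For a fold this is Lemma \ref{lemdouble}, since $E_s$ has canonical singularities and trivial canonical class. For a cap it is Proposition \ref{propmfs}. It remains to prove the following.

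\begin{prop}\label{proppur}
Suppose that the chain ends with a cap or a fold whose base $Z$ is not rationally connected. Then:

1) $\C(X)\supset\C(Z)$ is a quadratic extension, and its involution sends $\omega$ to $-\omega$;

2) $Y$ has a connected \'etale double cover;

3) the extension comes from an \'etale double cover of a smooth projective model of $Z$.
\end{prop}

In both cases we first construct the cover outside a small subset, and then extend it by purity.

\begin{theorem}[{\cite[X, 3.3 and 3.4]{SGA2}}]\label{thpur}
Let $\Sigma$ be a closed subset of a scheme $M$ of finite type. Assume that either $M$ is smooth and $\Sigma$ has codimension at least $2$, or $M$ is lci and $\Sigma$ has codimension at least $3$. Then every finite \'etale cover of $M\setminus\Sigma$ extends to one of $M$.
\end{theorem}

By Proposition \ref{propchain}.3, the topological space $Y$ is the quotient of $\bigsqcup V_i$ by $\tau$. So we can construct its covers by gluing topological covers of the $V_i$; they are algebraic by the Riemann existence theorem. We drop the index $s$ again.

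\subsection{Proof of Proposition \ref{proppur} for a fold}
A generator of $\omega_Y(X)$ has opposite residues on the two branches of a node, and its residue on $E$ is a non-zero multiple of $\omega$. So $\tau^*\omega=-\omega$, which proves (1).

The form $\omega$ does not vanish along any divisor of $E$. By Lemma \ref{lemimage}.2, no such divisor is pointwise fixed by $\tau$. So the image $\Sigma\subset Y$ of the fixed locus of $\tau$ has codimension at least $3$.

Take two copies of $\bigsqcup V_i$, and remove the preimages of $\Sigma$. For $i<s$, glue $E_i$ to $S_{i+1}$ within each copy. Glue each $p\in E$ in the first copy to $\tau(p)$ in the second. This gives a connected double cover of $Y\setminus\Sigma$. By Theorem \ref{thpur}, it extends to $Y$, which proves (2).

The pullback of the extended cover to the normal variety $V$ is trivial on a dense open set, hence trivial. So $\nu:V\to Y$ has two lifts $\sigma_+$ and $\sigma_-$, which differ at every point. By construction, $\sigma_+(p)=\sigma_-(\tau p)$ for general $p\in E$, and thus for all $p\in E$. So $\tau$ has no fixed points. Pulling back the \'etale map $E\to Z$ to a resolution of $Z$ proves (3). \qed

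\subsection{Proof of Proposition \ref{proppur} for a cap}
(i) \emph{The volume form.} The base $Z$ is dominated by $S$. By Lemma \ref{lemimage}.1, we have $\dim Z=n$. So the generic fibre of the Mori fibration is a conic over $\C(Z)$, and $S$ is a point of degree $2$ on it. Write its residue field as $\C(X)=\C(Z)(\sqrt\alpha)$, with the involution $\iota$.

Let $\tilde V\to V$ be the normalization in the quadratic extension $\C(V)(\sqrt\alpha)$. Over $\C(X)$ the conic becomes a line, so
$$\C(\tilde V)=\C(X)(t),$$
where $t=0$ and $t=\infty$ are the two points over $S$. The Galois involution acts as $\iota$ on $\C(X)$, and sends $t$ to $b/t$ for some $b\in\C(X)$.

Let $\Omega$ be a rational $(n+1)$-form on $V$ with the divisor $-S$. On the generic fibre of $\tilde V\dashrightarrow X$, it has simple poles at $0$ and $\infty$, and no other zeros or poles. Its residue along $S$ is a non-zero constant multiple of $\omega$. So, after rescaling,
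$$\Omega=\omega\wedge d\log t.\eqno{(*)}$$
The form $\Omega$ is invariant under the involution, and $\omega\wedge d\log b=0$. Hence $\iota^*\omega=-\omega$, which proves (1).

\smallskip
(ii) \emph{The extension $\C(\tilde V)\supset\C(V)$ is unramified at every divisor $D$ with $a(D,V,S)\leqslant1$.} Suppose that it is ramified at $D$, and let $\tilde D$ be the divisor over $D$. Since $a(D,V,S)=\ord_D\Omega+1$, we have
$$\ord_{\tilde D}\Omega+1=2\,a(D,V,S)\leqslant2.\eqno{(**)}$$
The valuation $\ord_{\tilde D}$ takes even values on $\C(Z)$, and an odd value at $\sqrt\alpha$. In particular, it is non-trivial on $\C(X)$. So its restriction to $\C(X)$ equals $r\cdot\ord_Q$ for a divisor $Q$ over $X$ and a positive integer $r$, which must be odd. Thus $\ord_Q$ takes even values on $\C(Z)$, i.e.\ $Q$ is ramified over $Z$.

At the generic point of $Q$, choose a uniformizer $u$ with $\iota^*u=-u$. Choose also units $z_2,\ldots,z_n\in\C(Z)$ that restrict to a transcendence basis of $\C(Q)$. Then
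$$\omega=h\,u^{l}\,d\log u\wedge d\log z_2\wedge\cdots\wedge d\log z_n,$$
where $h$ is a unit at $Q$, and $l=\ord_Q\omega+1\geqslant1$. The involution acts trivially on $\C(Q)$, so $\iota^*\omega=-\omega$ forces $l$ to be odd. By Lemma \ref{lemimage}.2, $l\neq1$. Hence $l\geqslant3$.

A wedge product of forms $d\log$ has at most a simple pole along any divisor. So $(*)$ gives $\ord_{\tilde D}\Omega+1\geqslant rl\geqslant3$, contradicting $(**)$.

\smallskip
(iii) \emph{The branch locus $\Sigma$ of $\tilde V\to V$ has codimension at least $3$.} By (ii), it contains no divisor. By Theorem \ref{thpur}, it lies in the singular locus of $V$.

Consider a component of the singular locus of codimension $2$. By Remark \ref{remadj}.1, it is not contained in $S$. Outside $S$, the variety $V$ is klt and $K_V$ is Cartier. So, near a general point of this component, $V$ is analytically the product of a Du Val singularity and a manifold. The exceptional divisors of the minimal resolution have log discrepancy $1$. By (ii) and Theorem \ref{thpur}, the cover is \'etale over this resolution. The fibre of the resolution is a tree of rational curves, so it is simply connected. Hence the cover is trivial near the point in question.

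\smallskip
(iv) \emph{Extension.} Over the normal variety $S\setminus\Sigma$, the cover $\tilde V\to V$ is trivial: its sheets are $t=0$ and $t=\infty$. So we can glue it to the trivial double covers of $V_1,\ldots,V_{s-1}$. We get a connected double cover of $Y\setminus\nu(\Sigma)$. By (iii) and Theorem \ref{thpur}, it extends to $Y$, which proves (2).

The pullback of the extended cover to $V$ is normal and generically agrees with $\tilde V$. So $\tilde V\to V$ is \'etale. Choose a resolution $\hat V\to V$ that maps regularly to a smooth projective model $\hat Z$ of $Z$. The general fibre of this map is $\PP^1$, so $\pi_1(\hat V)\simeq\pi_1(\hat Z)$ by \cite[Theorem 5.2]{K93}. Thus the cover of $\hat V$ induced by $\tilde V$ comes from an \'etale double cover of $\hat Z$. The function field of the latter is the algebraic closure of $\C(Z)$ in $\C(X)(t)$, which is $\C(X)$. This proves (3). \qed

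\subsection{Proof of Theorem \ref{thlci}}
Let $\mathcal B_n$ consist of the Calabi--Yau $n$-folds that occur with a cone, or with a cap or a fold whose base is rationally connected. This set is birationally bounded by Proposition \ref{propcone} and the first paragraph of this section.

If $X\notin\mathcal B_n$, then Proposition \ref{proppur} applies. It gives all of the second alternative except the parity of $n$. Let $\hat Z$ be a smooth projective variety with an \'etale double cover birational to $X$, as in that proposition. The only holomorphic forms of positive degree on $X$ are the multiples of $\omega$, and they are anti-invariant. So $\chi(\OO_{\hat Z})=1$, and
$$1+(-1)^n=\chi(\OO_X)=2\chi(\OO_{\hat Z})=2.$$
Hence $n$ is even. \qed

\section{Towards a classification}

\begin{proof}[Proof of Corollary \ref{corg}]
1. In the notation of Definition \ref{defmain}, let $Y$ be the connected component of $Y_{k-1}$ that contains $X$. It is lci, and adjunction gives $\omega_Y\simeq L_k^{-1}|_Y\simeq\OO_Y(-X)$. Apply Theorem \ref{thlci}.

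2. By part 1, there is a projective family over a base $T$ of finite type, such that each of our threefolds is birational to a fibre. Call the corresponding points of $T$ marked. By Noetherian induction, we can assume that $T$ is irreducible and the marked points are dense, and we are free to replace $T$ by a finite cover of a dense open subset. In particular, we can assume that the family is smooth.

The plurigenera are constant in the family, so its geometric generic fibre has Kodaira dimension $0$. This threefold has a $\Q$-factorial terminal model with torsion canonical class. Spread the model out over $T$. After shrinking $T$, all new fibres are birational to the old ones, are terminal, and have torsion canonical class. We can also assume that they are $\Q$-factorial, by \cite[Theorem 12.1.10]{KM92}.

The fibre at a marked point is now a minimal model of a smooth Calabi--Yau threefold $X$. By \cite{K89}, it is connected to $X$ by flops, and is smooth. Shrinking $T$ once more makes the new family smooth.
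\end{proof}

\begin{rem}
Calabi--Yau threefolds are often defined by the weaker conditions $K_X\sim0$ and $h^1(\OO_X)=0$. Those with holonomy smaller than $SU(3)$ are \'etale quotients of abelian threefolds or of products of a K3 surface and an elliptic curve. They form finitely many families by \cite{OS} and \cite{HK}. So Corollary \ref{corg}.2 holds with this definition too.
\end{rem}

\begin{quest}
1. Can the flops be removed from Corollary \ref{corg}.2? This concerns the number of minimal models of a given threefold, whose finiteness is predicted by the Morrison--Kawamata cone conjecture.

2. Does the second alternative of Theorem \ref{thlci} ever occur for a gCICY of even dimension? If not, then gCICYs are birationally bounded in every dimension.
\end{quest}

\end{document}
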